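# Kramers' law for the hypoelliptic Laplacian: every potential, every degree, fixed friction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be any smooth function on a closed Riemannian manifold. We prove that, at any fixed friction and low temperature, the low spectrum of Bismut's hypoelliptic Laplacian is real and semisimple in every degree. Its small eigenvalues agree, with relative error tending to zero, with those of an explicit Witten Laplacian whose metric depends on the Hessian of $V$. The two heat semigroups agree uniformly for all large times. No assumption is made on the critical set, and no spectral gap is needed. We deduce the Arrhenius law in terms of the persistence bar code of $V$, and the Eyring–Kramers formula in every degree.

## 1. Introduction

Let $(Q,g)$ be a closed Riemannian manifold of dimension $n$, and let $V\in C^\infty(Q;\mathbb R)$. The Langevin process with temperature $h>0$ and friction $\gamma>0$ is
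$$dq=p\,dt,\qquad Dp=-\nabla V\,dt-\gamma p\,dt+\sqrt{2\gamma h}\,dB .$$
Bismut's hypoelliptic Laplacian $P_{h,\gamma}$ [B] extends minus its generator to differential forms on $X=TQ\simeq T^*Q$. We recall the definition in §2. The operator commutes with $d$, but it is neither elliptic nor self-adjoint.

Nier and Shen [NS] studied boundary conditions for this operator as a first step toward a stated goal: an accurate description of its low spectrum as $h\to0$, for possibly non-Morse potentials. We give such a description on closed manifolds. Our method does not use boundary problems.

### 1.1 Previous results

For the self-adjoint Witten Laplacian, Le Peutrec, Nier and Viterbo proved the Eyring–Kramers formula on forms for generic Morse functions [LNV1]. In [LNV2] they showed that the bar code of $V$ gives the exponential rates when $V$ has finitely many critical values, and they conjectured this for all $V$. Prefactors for some degenerate overdamped problems are computed in [BG, ABM].

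For $P_{h,\gamma}$, the best results known to me are the following.

- **Fixed temperature, $\gamma\to\infty$.** Bismut and Lebeau [BL] proved convergence to the Witten Laplacian. Wang [W] recently treated this limit for scalar operators with decaying forces.
- **Fixed friction, functions, Morse potentials on $\mathbb R^n$.** Kramers' formula [K] for the eigenvalues was proved by Hérau, Hitrik and Sjöstrand [HHS] and generalized in [BLM, De]. The version for transition times is in [LRS].
- **Fixed friction, forms.** Shen [S] treated Morse potentials with a metric that is Euclidean in Morse coordinates near the critical points.
- **Non-Morse potentials, forms.** Nier, Sang and White [NSW] compared the small eigenvalues with those of the Witten Laplacian when $V$ has finitely many critical values. In our units they require $\gamma\gtrsim h^{-1/2}\varrho_h^{-1}$, where $\varrho_h$ is a spectral gap of the Witten Laplacian. This means $\gamma\gtrsim h^{-3/2}$ for Morse functions, and exponentially large friction with the gap available in general.

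### 1.2 Results

Fix a smooth function $m:\mathbb R\to(0,\infty)$, constant near $+\infty$, with
$$m(s)=\frac{2}{1+\sqrt{1-4s}}\qquad(s\le0).$$
Any such extension to $s>0$ will do. Define the *Kramers mobility*
$$K=\gamma^{-1}m(\gamma^{-2}\operatorname{Hess}V),$$
and extend it multiplicatively to forms on $Q$. Put
$$\langle w,w'\rangle_K=\int_Q\langle Kw,w'\rangle\,e^{-V/h}d\mathrm{vol}_g,\qquad W_{h,\gamma}=h(dd^*+d^*d),$$
where $d^*$ is the adjoint of $d$ for this product. Thus $W_{h,\gamma}$ is a Witten Laplacian. On functions it equals $-he^{V/h}\operatorname{div}(e^{-V/h}K\nabla\,\cdot\,)$.

Let $\nu_{k,1}\le\nu_{k,2}\le\cdots$ be its nonzero eigenvalues on closed $(k+1)$-forms. Let $\pi:X\to Q$ be the projection, and let $T_0u$ be the Maxwellian average over the fibres of the horizontal part of a form $u$. Set
$$\varepsilon=\sqrt h/\gamma,\qquad \Lambda=2+\gamma^{-2}\|V\|_{C^4}.$$

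**Theorem 1.** *There is $a>0$, depending only on $(Q,g)$ and $m$, with the following property. Let $C=\Lambda^a$ and $c=1/C$. For all $V,h,\gamma$ with $\varepsilon\le c$, the following statements hold.*

**(a)** *The spectrum of $P_{h,\gamma}$ in $\{\operatorname{Re}z\le c\gamma\}$ consists of finitely many real, nonnegative, semisimple eigenvalues. The kernel in degree $k$ has dimension $b_k(Q)$. For $0\le\delta\le c\gamma$, the spectral projector $\Pi_\delta$ of $[0,\delta]$ satisfies, in the $L^2$ norm of §2,*
$$\|\Pi_\delta\|\le C,\qquad \|e^{-tP_{h,\gamma}}(1-\Pi_\delta)\|\le Ce^{-\delta t}\quad(t\ge0).$$

**(b)** *Let $\lambda_{k,1}\le\lambda_{k,2}\le\cdots$ be the eigenvalues of $P_{h,\gamma}$ in $(0,c\gamma]$ on closed $(k+1)$-forms. The eigenvalues in $(0,c\gamma]$ in degree $k$ are the $\lambda_{k,j}$ and the $\lambda_{k-1,j}$. If $\nu_{k,j}\le c\gamma/2$, then $\lambda_{k,j}$ exists. Whenever $\lambda_{k,j}$ exists, so does $\nu_{k,j}$, and*
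$$\Big|\frac{\lambda_{k,j}}{\nu_{k,j}}-1\Big|\le\min\Big\{\frac12,\ C\Big(\varepsilon+\frac{\nu_{k,j}}{\gamma}\Big)^{1/12}\Big\}.$$

**(c)** *For all $t>0$, in the operator norm of $\langle\cdot,\cdot\rangle_K$,*
$$\big\|T_0\,e^{-tP_{h,\gamma}}\pi^*-e^{-tW_{h,\gamma}}\big\|\le C\Big(\varepsilon+\frac1{\gamma t}\Big)^{1/24}.$$

The error in (b) is relative, so it is meaningful for exponentially small eigenvalues. It is uniform in $j$, although the number of eigenvalues in the window may tend to infinity. For given $V$, the constants are uniform for $\gamma\ge\gamma_0>0$. The theorem therefore covers fixed friction together with the regimes of [BL] and [NSW].

On functions, $T_0e^{-tP_{h,\gamma}}\pi^*f(q)$ is the expectation of $f(q_t)$ when $q_0=q$ and $p_0$ is Maxwellian. So (c) is an overdamped approximation at fixed friction, valid on all long time scales. To my knowledge, (b) and (c) are new for general potentials at fixed friction even in degree zero.

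Let $\ell_{k,1}\ge\ell_{k,2}\ge\cdots$ be the lengths of the finite bars in the degree $k$ persistent homology of the sublevel sets of $V$, with real coefficients. Complete the list by zeros if it is finite.

**Corollary 2 (Arrhenius law).** *There is $\theta>0$ such that the following holds for every smooth $V$ and every friction $\gamma=\gamma(h)\ge h^\theta$. If $\ell_{k,j}>0$, then $\lambda_{k,j}$ exists for small $h$, $\lambda_{k,j}/\nu_{k,j}\to1$, and*
$$\lim_{h\to0}\,-h\log(\gamma\lambda_{k,j})=\ell_{k,j}.$$
*If $\ell_{k,j}=0$, then $\gamma\lambda_{k,j}\ge e^{-o(1)/h}$ whenever $\lambda_{k,j}$ exists.*

**Corollary 3 (prefactors).** *Fix $\gamma>0$ and let $h\to0$.*

**(i)** *Let $Q$ be oriented, and let $V$ be Morse with distinct critical values and distinct finite bar lengths. At a critical point $y$ with Hessian eigenvalues $\mu_i$, set*
$$\Theta_\gamma(y)=\prod_i|\mu_i|^{-1/2}\prod_{\mu_i<0}\frac{\sqrt{\gamma^2+4|\mu_i|}-\gamma}{2}.$$
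*If the bar of length $\ell_{k,j}$ is born at $y$ and dies at $y'$, then*
$$\lambda_{k,j}\sim\frac{\varkappa^2}{2\pi}\,\frac{\Theta_\gamma(y')}{\Theta_\gamma(y)}\,e^{-(V(y')-V(y))/h}.$$
*Here $\varkappa$ is the metric-independent homological constant of [LNV1], equal to $\pm1$ for $k=0$.*

**(ii)** *Let $V$ be arbitrary and $\ell_{k,j}>0$. The relation $\lambda_{k,j}\sim\nu_{k,j}$ persists if $K$ is replaced by any smooth positive symmetric field that equals $2\big(\gamma+\sqrt{\gamma^2+4(\operatorname{Hess}V)_-}\big)^{-1}$ at the critical points. Here $s_-=\max(-s,0)$.*

For example, if no critical point has a negative Hessian eigenvalue, the usual overdamped mobility $1/\gamma$ gives the exact leading prefactors at every friction.

The exponents in Theorem 1 are not optimized. We do not treat manifolds with boundary or noncompact manifolds.

### 1.3 Method

The operator is symmetric for an indefinite Hermitian form found by Bismut; see [B] and [NS, §6.6]. Positivity of such a form on small eigenspaces was used in [BL, HHS, NSW].

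Our main estimate, Proposition 6, computes this form on *every* approximate eigenvector in the left half-plane: it is close to $\|T_0u\|_K^2$. The estimate is local, so it reduces to quadratic potentials, degenerate ones included. It makes the low spectrum "of positive type" in the sense of [LMM], which replaces a spectral gap.

We then compare the two complexes by almost isometric maps that commute *exactly* with $d$. Dodziuk's min–max formula [Do] turns this into relative eigenvalue bounds. No tunnelling estimate is needed.

## 2. The operator

From now on $C$ denotes varying constants bounded by a power of $\Lambda$, with exponent depending only on $(Q,g)$ and $m$. The same applies to $1/c$ and to the constants in $O(\cdot)$. We assume $\varepsilon\le c$. Repeated indices are summed.

### 2.1 Units

Replace $g$ by $\varepsilon^{-2}g$, measure time in units of $1/\gamma$, and put $v=p/\gamma$ and $U=V/h$. Friction and temperature become $1$. In the new metric,
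$$|\nabla^jU|\le C\varepsilon^{j-2}\quad(1\le j\le4).\tag{2.1}$$
The curvature and its first derivative are $O(\varepsilon^2)$, and the injectivity radius is at least $c/\varepsilon$.

Write $M=\operatorname{Hess}U$. In §§2–6, $K=m(M)$. Then $c\le K\le C$ and $|\nabla^jK|\le C\varepsilon^j$ for $j=1,2$.

For forms on $Q$, $\langle\cdot,\cdot\rangle$ is the product of $L^2(e^{-U})$, and $\langle w,w'\rangle_K=\langle Kw,w'\rangle$. With $W=dd^*+d^*d$ for the latter product, $W_{h,\gamma}=\gamma W$.

### 2.2 Definition

Let $(e_i)$ be a local orthonormal frame, with connection forms $\omega^i_j$ and curvature forms $\Omega^i_j$. Write $v=v_ie_i$. The dual forms $e^i$ and the forms $\hat e^i=dv_i+\omega^i_jv_j$ identify $T^*X$ with $\pi^*(T^*Q\oplus T^*Q)$.

We use the same letters for exterior multiplication, and $\iota_i,\hat\iota_i$ for the dual contractions. If $\nabla_i$ is the horizontal covariant derivative, then
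$$d=e^i\nabla_i+\hat e^i\partial_{v_i}+\rho,\qquad\rho=v_j\,\Omega^i_j\,\hat\iota_i.\tag{2.2}$$

Declare the coframe $(f^i,\hat e^i)$ orthonormal, where $f^i=e^i+\hat e^i$. Put $H=U+|v|^2/2$. Let $\mathcal H$ be the space of $L^2$ forms for the measure $(2\pi)^{-n/2}e^{-H}dq\,dv$. Let $\mathcal S$ consist of the forms $u$ such that $e^{-H/2}u$ decreases rapidly with all its derivatives.

The operator $\hat N=\hat e^i(\hat\iota_i-\iota_i)$ counts the factors $\hat e^i$ in the basis $(f^i,\hat e^i)$. Let $r$ replace $v$ by $-v$ in the coefficients of a form. Then $J=(-1)^{\hat N}r$ is a unitary involution, and Bismut's Hermitian form is
$$[u,u']=\langle Ju,u'\rangle.$$
Write $\dagger$ for the corresponding adjoint. We have $(e^i)^\dagger=\hat\iota_i$ and $(\hat e^i)^\dagger=\iota_i-\hat\iota_i$. With $U_i=\nabla_iU$, it follows that
$$d^\dagger=\hat\iota_i(U_i-\nabla_i)+(\hat\iota_i-\iota_i)(v_i-\partial_{v_i})+\rho^\dagger.\tag{2.3}$$
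Define
$$P=dd^\dagger+d^\dagger d,\qquad P_{h,\gamma}=\gamma P.$$
Up to a Gaussian conjugation and a dilation of the fibres, $P$ is the operator $2b^2B^{\phi_b}_{\mathfrak h}$ of [NS], for $b=\sqrt2\,\varepsilon$ and the trivial line bundle with metric $e^{-V/h}$.

Put $N=-\Delta_v+v\cdot\partial_v$, $\mathcal N=N+\hat N$, and $\nabla_Y=v_i\nabla_i-U_i\partial_{v_i}$. The last operator is skew-symmetric. From (2.2) and (2.3),
$$P=\mathcal N-\nabla_Y+M_{ij}e^i\hat\iota_j+\mathcal R.\tag{2.4}$$
Here $\mathcal R$ is a polynomial of degree at most two in $(v,\partial_v)$, whose matrix coefficients depend only on $q$ and are $O(\varepsilon^2)$.

Indeed, the two vertical terms give $\mathcal N$, and the mixed terms give $-\nabla_Y$. The two horizontal terms give $e^i\hat\iota_j[\nabla_i,U_j-\nabla_j]$, which is the Hessian term plus curvature. All the $e^i$ and $\hat\iota_j$ anticommute, so the terms containing $\rho$ or $\rho^\dagger$ involve neither horizontal derivatives nor $U_i$.

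Let $\|u\|_{\pm1}=\|(1+N)^{\pm1/2}u\|$. Then $\||v|u\|+\|\partial_vu\|\le C\|u\|_1$, and (2.4) gives
$$\operatorname{Re}\langle Pu,u\rangle\ge\tfrac12\|u\|_1^2-C\|u\|^2.\tag{2.5}$$

### 2.3 Facts for fixed parameters

We use three consequences of Lebeau's subelliptic estimates ([Le], recalled in [NS, §1.1]). No uniformity in the parameters is needed.

1. If $u\in\mathcal H$ and $(P-z)u\in\mathcal S$ for some $z\in\mathbb C$, then $u\in\mathcal S$.
2. For large real $s$, $(P+s)\mathcal S=\mathcal S$.
3. For $u$ supported in a fixed compact set, $\|Pu\|+\|u\|$ controls the $H^{2/3}$ norm of $u$.

We also write $P$ for the closure of $P|_{\mathcal S}$ in $\mathcal H$. By (2.5) and fact 2, $P+C$ is maximal accretive. By (2.5) and fact 3, it has compact resolvent. Since $JPJ\subset P^*$ and both become bijective after adding a large constant, $P^*=JPJ$.

By fact 1, generalized eigenvectors lie in $\mathcal S$. The spectrum is therefore the same as for the weighted fibre metrics of [BL, NS].

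### 2.4 Two averages

Let $\bar u(q)$ be the mean of $u(q,v)$ for the standard Gaussian law of $v$. Define forms $T_0u$ and $T_1u$ on $Q$ by applying to $\bar u$ the algebra homomorphisms
$$T_0:\ e^i\mapsto e^i,\ \hat e^i\mapsto0,\qquad\qquad T_1:\ e^i\mapsto0,\ \hat e^i\mapsto e^i.$$
The fibre pairing underlying $[\cdot,\cdot]$ vanishes on $(e^i,e^j)$ and equals $\delta_{ij}$ on $(e^i,\hat e^j)$. Taking determinants gives
$$[\pi^*w,u]=\langle w,T_1u\rangle.\tag{2.6}$$

## 3. Quadratic potentials

In this section the base is $\mathbb R^n$ and $U$ is a polynomial of degree at most two with $\|M\|\le\Lambda$. **No bound on its linear part is assumed.**

Now $P$ is given by (2.4) with $\mathcal R=0$. It is the sum of a constant matrix and the scalar Kramers–Fokker–Planck operator. The latter is essentially maximal accretive on $C_c^\infty$ [HN, Prop. 5.5]. Its semigroup is the Langevin Markov semigroup $\mathsf M_t$, with $\|\mathsf M_t\|\le1$ and $\mathsf M_t^*=r\mathsf M_tr$.

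First let $n=1$ and $U''=\mu$. If $\mu\ne0$, we translate $x$ and rescale the measure so that $U=\mu x^2/2$. If $\mu\le0$, define $\kappa\ge0$ by $\kappa(1+\kappa)=-\mu$, so that $m(\mu)=1/(1+\kappa)$, and put
$$\phi=\exp\!\big(-\tfrac\kappa2((1+\kappa)x+v)^2\big).$$
For $0<\sigma\le1$, define a closed subspace $Z\subset\mathcal H$ and a number $m_0$ as follows.

| Case | $Z$ | $m_0$ |
|---|---|---|
| $-\sigma^2\le\mu\le\sigma^2$ | $\ker\mathcal N=\{u_0(x)+u_1(x)(dx+dv)\}$ | $1$ |
| $\mu>\sigma^2$ | constant functions | $m(\mu)$ |
| $\mu<-\sigma^2$ | $\mathbb C\,\phi\,(dx+m_0\,dv)$ | $m(\mu)$ |

Let $K_0$ be $1$ on functions and $m_0$ on one-forms.

**Lemma 4.** *Let $n=1$ and $\tau=\sigma^{-3}$. Then:*

1. *$\|e^{-tP}\|\le C$ for all $t\ge0$;*
2. *$\tau^{-1}\int_\tau^{2\tau}\operatorname{dist}(e^{-tP}u,Z)^2\,dt\le C\sigma^2\|u\|^2$ for all $u\in\mathcal H$;*
3. *for $u\in Z$, we have $T_1u=K_0T_0u$, $[u,u]=\langle K_0T_0u,T_0u\rangle$ and $\|u\|\le C\|T_0u\|$.*

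*Proof.* The drift matrix and its exponential are
$$A=\begin{pmatrix}0&1\\-\mu&-1\end{pmatrix},\qquad e^{tA}=\begin{pmatrix}\dot\psi+\psi&\psi\\-\mu\psi&\dot\psi\end{pmatrix},$$
where $\ddot\psi+\dot\psi+\mu\psi=0$, $\psi(0)=0$ and $\dot\psi(0)=1$. By (2.4), $e^{-tP}$ acts by $\mathsf M_t$ on coefficients and by pull-back under $e^{tA}$ on constant forms. It multiplies $dx\wedge dv$ by $e^{-t}$.

*The case $\mu>0$.* Put $\theta=\min(\mu,1)/2$. The function $\mu x^2+v^2+\theta xv$ lies between $3/4$ and $5/4$ times $\mu x^2+v^2$. Its derivative along $e^{tA}$ is
$$-(2-\theta)v^2-\theta\mu x^2-\theta xv\le-\tfrac\theta2(\mu x^2+v^2).$$
Hence $\|e^{tA}\|\le Ce^{-c\mu t}$ in the coordinates $(\sqrt\mu\,x,v)$.

In these coordinates the measure is a multiple of the standard Gaussian, and $e^{tA}$ is a contraction. By Mehler's formula, $\mathsf M_t$ acts on the $j$-th Hermite space as the $j$-th symmetric power of its transpose. So $\mathsf M_t$ has norm at most $Ce^{-c\mu t}$ on functions of mean zero.

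The diagonal entries of $e^{tA}$ are unchanged by rescaling $x$, and $\psi$ is their difference. Thus $\|e^{tA}\|\le Ce^{-c\mu t}$ in the coordinates $(x,v)$ as well. This proves statement 1 for $\mu>0$, together with
$$\operatorname{dist}(e^{-tP}u,\mathbb C1)\le Ce^{-c\mu t}\|u\|.\tag{3.1}$$

*The case $\mu\le0$.* The covectors $dx+dv/(1+\kappa)$ and $dv-\kappa\,dx$ form a basis with condition number at most $C$. Pull-back multiplies them by $e^{\kappa t}$ and $e^{-(1+\kappa)t}$. This proves statement 1 for $\mu=0$.

For $\mu<0$ and $t>0$, we compute the singular values of $\mathsf M_t$. The self-adjoint operator $r\mathsf M_t$ is the transition operator of $y\mapsto By+\xi$, where $B=e^{tA}\operatorname{diag}(1,-1)$ and $\xi$ is a nondegenerate Gaussian vector. We have $\det B=-e^{-t}$ and
$$\operatorname{tr}B=\psi(t)=e^{-t/2}\,\frac{\sinh((\kappa+\frac12)t)}{\kappa+\frac12}>1-e^{-t}.$$
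So $B$ has eigenvalues $\beta>1$ and $-e^{-t}/\beta$. Also $e^{\kappa t}\le1+(1+2\kappa)\psi(t)\le(2+2\kappa)\beta$.

Let $p_j$ be the $j$-step transition density with respect to Lebesgue measure. By self-adjointness and a linear change of variables,
$$\operatorname{Tr}(r\mathsf M_t)^{2j}=\iint p_j(y,y')p_j(y',y)\,dy\,dy'=\int p_{2j}(y,y)\,dy=\frac1{|\det(1-B^{2j})|}.$$
The last expression equals $\sum_{l,l'\ge0}\big(\beta^{-1-l}(e^{-t}/\beta)^{l'}\big)^{2j}$. Since this holds for all $j\ge1$, the two largest singular values of $\mathsf M_t$ are $\beta^{-1}$ and $\beta^{-2}$. In particular $e^{\kappa t}\|\mathsf M_t\|\le C$, which proves statement 1.

On functions of $s=\sqrt\kappa((1+\kappa)x+v)$, the generator is $\kappa(\partial_s^2+s\partial_s)$. Hence $\mathsf M_t\phi=e^{-\kappa t}\phi$. The exterior square of $\mathsf M_t$ has norm $\beta^{-3}$. Applying it to $\varphi\wedge\phi$, for a function $\varphi$, gives
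$$\operatorname{dist}(e^{\kappa t}\mathsf M_t\varphi,\mathbb C\phi)\le e^{2\kappa t}\beta^{-3}\|\varphi\|\le Ce^{-\kappa t}\|\varphi\|.$$
The other three components of a form decay at least like $Ce^{-\kappa t}$. Since $\kappa\ge c|\mu|$,
$$\operatorname{dist}\big(e^{-tP}u,\ \mathbb C\,\phi\,(dx+m(\mu)dv)\big)\le Ce^{-c|\mu|t}\|u\|.\tag{3.2}$$

*Statement 2.* For $|\mu|>\sigma^2$, use (3.1), (3.2) and $e^{-c/\sigma}\le C\sigma$. For $|\mu|\le\sigma^2$, put $u_t=e^{-tP}u$. By (2.4),
$$\tfrac{d}{dt}\|u_t\|^2+2\langle\mathcal Nu_t,u_t\rangle\le C\sigma^2\|u_t\|^2.$$
The spectrum of $\mathcal N$ consists of nonnegative integers, so $\operatorname{dist}(u_t,Z)^2\le\langle\mathcal Nu_t,u_t\rangle$. Integrate and use statement 1.

*Statement 3.* This is immediate in the first two cases of the table. In the third, Gaussian integration gives, with $I=\sqrt{2\pi/|\mu|}$,
$$\|\phi\|^2=I,\qquad\|\bar\phi\|^2=\frac I{1+\kappa},\qquad\langle r\phi,\phi\rangle=\frac I{1+2\kappa}.$$
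For $u=\phi\,(dx+m_0dv)$ we have $T_0u=\bar\phi\,dx$ and $T_1u=m_0\bar\phi\,dx$. Finally,
$$[u,u]=\big(1-(1-m_0)^2\big)\frac I{1+2\kappa}=\frac I{(1+\kappa)^2}=m_0\|\bar\phi\|^2.\qquad\square$$

The last identity is the source of the Kramers mobility.

**Lemma 5.** *In any dimension, let $u\in C_c^\infty$, $\operatorname{Re}z\le0$ and $0<\sigma\le1$. With $\mathcal E=\sigma\|u\|+\sigma^{-3}\|(P-z)u\|_{-1}$,*
$$\|T_1u-KT_0u\|\le C\mathcal E,\qquad\big|[u,u]-\|T_0u\|_K^2\big|\le C\mathcal E\|u\|,\qquad\|u\|\le C\|T_0u\|+C\mathcal E.\tag{3.3}$$

*Proof.* Diagonalize $M$. Then $\mathcal H$, $e^{-tP}$, $J$, $T_0$, $T_1$ and $K$ are tensor products of their one-dimensional versions. Let $Z=\bigotimes Z_i$ and $K_0=\bigotimes K_{0,i}$.

Statements 1 and 3 of Lemma 4 pass to tensor products. So does statement 2: use statement 1 in the other factors, and the inequality $1-\Pi_Z\le\sum_i(1-\Pi_{Z_i})$ for the orthogonal projections.

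By (2.5) and statement 1, $\int_0^t\|e^{-sP}w\|_1^2\,ds\le Ct\|w\|^2$ for $t\ge1$. The same holds for the adjoint semigroup $Je^{-sP}J$. By duality, the integral in
$$u=e^{tz}e^{-tP}u+\int_0^te^{sz}e^{-sP}(P-z)u\,ds$$
has norm at most $Ct\|(P-z)u\|_{-1}$. Take the distance to $Z$ and average over $t\in[\tau,2\tau]$. This gives $\operatorname{dist}(u,Z)\le C\mathcal E$. Now apply statement 3 to $\Pi_Zu$, and use $\|K-K_0\|\le C\sigma^2$. $\square$

## 4. The main estimate

We return to the closed manifold.

**Proposition 6.** *For $u\in\mathcal S$, $\operatorname{Re}z\le0$ and $0<\sigma\le1$, the three estimates (3.3) hold with*
$$\mathcal E=(\sigma+\sigma^{-3}\varepsilon^{1/3})\|u\|+\sigma^{-3}\|(P-z)u\|.$$

*Proof.* Conjugate by $e^{-H/2}$ on phase space and by $e^{-U/2}$ on the base, both here and in the quadratic models. The measures become unweighted, and $N$ becomes $-\Delta_v+|v|^2/4-n/2$. The operator $\nabla_Y$ is unchanged, and $\mathcal R$ keeps its form. In an orthonormal frame, $J$, $T_0$ and $T_1$ are given by the same formulas on $X$ as in the models.

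*Step 1: cutoffs.* Let $L=\varepsilon^{-1/3}$. Choose functions $\chi_\alpha$ on $Q$, supported in balls $B(q_\alpha,L)$, with
$$\textstyle\sum\chi_\alpha^2=1,\qquad\sum|\nabla\chi_\alpha|^2\le CL^{-2}.$$
Let $\vartheta$ be a fixed smooth function of $\varepsilon|v|$, equal to $1$ for $\varepsilon|v|\le1/2$ and to $0$ for $\varepsilon|v|\ge1$. Then
$$\|(1-\vartheta)u\|+\|[P,\vartheta]u\|\le C\varepsilon\|u\|_1.\tag{4.1}$$
The only delicate term is the force, which can have size $1/\varepsilon$. But $\nabla U\cdot\partial_v\vartheta$ is bounded and supported in $\{\varepsilon|v|\ge1/2\}$, so it is at most $C\varepsilon|v|$.

Put $u_\alpha=\chi_\alpha\vartheta u$. Since $[P,\chi_\alpha]=-v\cdot\nabla\chi_\alpha$,
$$\sum\|u_\alpha\|_1^2\le C\|u\|_1^2,\qquad\sum\|(P-z)u_\alpha\|^2\le C\|(P-z)u\|^2+CL^{-2}\|u\|_1^2.\tag{4.2}$$

*Step 2: comparison with a model.* On $B(q_\alpha,L)$, use normal coordinates $x$ and the radially parallel frame $e_j=\Phi_{ij}(x)\partial_{x_i}$. The matrix $\Phi$ and the volume density are $1+O(\varepsilon^2L^2)$. The Christoffel symbols and the connection forms are $O(\varepsilon^2L)$.

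Let $U_\alpha$ be the second-order Taylor polynomial of $U$ at $x=0$, and let $P_\alpha$ be the corresponding model operator. By (2.1),
$$g^{kl}\partial_lU-\partial_kU_\alpha=O(\varepsilon L^2),\qquad M(x)-M(0)=O(\varepsilon L),\qquad K(x)-K(0)=O(\varepsilon L).$$

Regard $u_\alpha$ as a form on $\mathbb R^{2n}$ by replacing $e^i,\hat e^i$ with the standard coframe. Change variables in its coefficients only, setting $\tilde u_\alpha(x,w)=u_\alpha(x,\Phi(x)^{-1}w)$. Since $|v|\le1/\varepsilon$ on the support and $\varepsilon L^2=L^{-1}$,
$$\|\tilde u_\alpha-u_\alpha\|\le C\varepsilon^2L^2\,\||v|\partial_vu_\alpha\|\le CL^{-1}\|u_\alpha\|_1.\tag{4.3}$$

The variable $w$ is the coordinate velocity. Hence, in the variables $(x,w)$,
$$\nabla_Y=w\cdot\partial_x-\big(\Gamma^k_{ij}w_iw_j+g^{kl}\partial_lU\big)\partial_{w_k}+O(\varepsilon^2L)\,w,$$
where the last term is a matrix linear in $w$. So the difference between $P$, written in these variables, and $P_\alpha$ contains **no $x$-derivative**. By (2.4) it consists of:

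- monomials of degree at most two in $(w,\partial_w)$, with $x$-dependent coefficients $O(\varepsilon L^2)$;
- monomials $w_iw_j\partial_{w_k}$, with $x$-dependent coefficients $O(\varepsilon^2L)$.

Monomials of degree at most two are bounded from $\|\cdot\|_1$ to $\|\cdot\|_{-1}$. In the cubic terms, one factor $w$ is $O(1/\varepsilon)$ on the support. Therefore
$$\|(P_\alpha-z)\tilde u_\alpha\|_{-1}\le C\|(P-z)u_\alpha\|+CL^{-1}\|u_\alpha\|_1.$$
Apply Lemma 5 to $\tilde u_\alpha$. Using (4.3) and the bounds on $K$ and on the density, we obtain (3.3) for $u_\alpha$ on $X$, with error
$$\mathcal E_\alpha=\sigma\|u_\alpha\|+\sigma^{-3}\big(\|(P-z)u_\alpha\|+L^{-1}\|u_\alpha\|_1\big).$$

*Step 3: summation.* By (2.5), $\|u\|_1\le C(\|u\|+\|(P-z)u\|)$. With (4.2), this gives $\sum\mathcal E_\alpha^2\le C\mathcal E^2$.

The operators $J,T_0,T_1,K$ commute with the $\chi_\alpha$. Sum the first and third local estimates in squares, and the second by Cauchy–Schwarz. This gives (3.3) for $\vartheta u$. Finally, (4.1) removes $\vartheta$. $\square$

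## 5. Reality of the spectrum and semigroup bounds

Combine the second and third estimates of Proposition 6. Choosing first $\sigma$ and then $\varepsilon$ small, we get
$$c_1\|u\|^2\le[u,u]+C_1\|(P-z)u\|^2\tag{5.1}$$
for $\operatorname{Re}z\le0$. After adjusting the constants, (5.1) holds for $\operatorname{Re}z\le\delta_0$, where $\delta_0\ge c$ and $C_1\delta_0^2\le c_1/2$. By closure it holds on the domain of $P$.

**Eigenvalues.** Let $Pu=\lambda u$ with $u\ne0$ and $\operatorname{Re}\lambda\le\delta_0$. By (5.1), $[u,u]>0$. Since $[Pu,u]$ is real, $\lambda$ is real.

If $u=(P-\lambda)u'$, then $[u,u]=[u',(P-\lambda)u]=0$, which is impossible. So $\lambda$ is semisimple. The forms $du$ and $d^\dagger u$ lie in the same eigenspace, so
$$\lambda[u,u]=[du,du]+[d^\dagger u,d^\dagger u]\ge0.$$

**Uniform positivity.** For $0\le\delta\le\delta_0$, let $E_\delta\subset\mathcal S$ be the range of $\Pi_\delta$. It is finite-dimensional and invariant under $d$ and $d^\dagger$. Distinct eigenspaces are $[\cdot,\cdot]$-orthogonal. Hence $[\cdot,\cdot]$ is positive definite on $E_\delta$, and $P$ is the Hodge Laplacian of this complex.

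Let $c_*>0$ be the minimum of $[u,u]$ over $u\in E_{\delta_0}$ with $\|u\|=1$. For a minimizer,
$$c_*\|Pu\|^2\le[Pu,Pu]\le\delta_0^2c_*.$$
Then (5.1) with $z=0$ gives $c_1\le c_*+C_1\delta_0^2$. Thus, whatever the dimension of $E_{\delta_0}$,
$$\tfrac{c_1}2\|u\|^2\le[u,u]\le\|u\|^2\qquad(u\in E_{\delta_0}).\tag{5.2}$$

Since $P^*=JPJ$, the projector $\Pi_\delta$ is $[\cdot,\cdot]$-orthogonal. It therefore commutes with $d$ and $d^\dagger$ on $\mathcal S$. Moreover $\frac{c_1}2\|\Pi_\delta u\|^2\le[u,\Pi_\delta u]$, so $\|\Pi_\delta\|\le C$.

**The resolvent.** We have $|\operatorname{Im}z|\,|[u,u]|\le\|(P-z)u\|\|u\|$. With (5.1), this gives
$$\|(P-z)^{-1}\|\le C(1+|\operatorname{Im}z|^{-1})\qquad(\operatorname{Re}z\le\delta_0).$$
The function $G(z)=(P-z)^{-1}(1-\Pi_{\delta_0})$ is holomorphic on this half-plane and obeys the same bound.

For real $x\le\delta_0/2$, apply the maximum principle to $((z-x)^2-\delta_0^2/4)\,G(z)$ on the disc $|z-x|\le\delta_0/2$. On the boundary the scalar factor has modulus $\delta_0|\operatorname{Im}z|$. So $\|G(z)\|\le C$ for $|z-x|\le\delta_0/4$. Hence $\|G(z)\|\le C$ on all of $\{\operatorname{Re}z\le\delta_0/2\}$.

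**The semigroup.** We use the Gearhart–Prüss argument. Let $u\in\ker\Pi_{\delta_0}$ and $u_t=e^{-tP}u$. By (2.5), $\frac d{dt}\|u_t\|^2\le2C_2\|u_t\|^2$. Plancherel's theorem gives
$$\int_{\mathbb R}\|G(x+is)u\|^2\,ds\le C\|u\|^2$$
for $x\le-C_2-1$. The resolvent identity and the bound on $G$ extend this to all $x\le\delta_0/2$.

By the Paley–Wiener theorem, $\int_0^\infty e^{\delta_0t}\|u_t\|^2dt\le C\|u\|^2$. Integrating the differential inequality for $e^{\delta_0t}\|u_t\|^2$ then gives $\|u_t\|\le Ce^{-\delta_0t/2}\|u\|$.

On $E_{\delta_0}$ we use (5.2) and the spectral theorem. Altogether,
$$\|e^{-tP}\|\le C,\qquad\|e^{-tP}(1-\Pi_\delta)\|\le Ce^{-\delta t}\quad(0\le\delta\le\delta_0/2).\tag{5.3}$$
This proves Theorem 1(a), except for the dimension of the kernel.

For $0<\delta\le\delta_0/2$, let $G_\delta=\int_0^\infty e^{-tP}(1-\Pi_\delta)\,dt$ be the inverse of $P$ on $\ker\Pi_\delta$, extended by zero on $E_\delta$. Then $\|G_\delta\|\le C/\delta$. By fact 1 of §2.3, $G_\delta$ preserves $\mathcal S$, and so it commutes there with $d$ and $d^\dagger$.

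## 6. Comparison with the Witten Laplacian

In this section $E_\delta$ carries the product $[\cdot,\cdot]$, and forms on $Q$ carry $\langle\cdot,\cdot\rangle_K$. Adjoints, and norms of maps between these spaces, refer to these products.

### 6.1 An exact chain map

The average $T_0$ need not commute with $d$ when there is curvature. We correct it with a probabilistic version of the Mathai–Quillen construction [MQ]; compare [Ni].

Fix an isometric embedding of the original manifold in a Euclidean space, and dilate it by $1/\varepsilon$. The second fundamental form $\mathrm{II}$ and its derivative are then $O(\varepsilon)$. Let $\xi$ be a standard Gaussian vector in the ambient space, and let $s_\xi(q)$ be its projection on $T_qQ$. Define
$$Tu=\mathbb E\,[s_\xi^*u].$$
For $u\in\mathcal S$ we may differentiate under the expectation, so $Td=dT$.

We have $s_\xi^*e^i=e^i$ and $s_\xi^*\hat e^i=\langle\mathrm{II}(\cdot,e_i),\xi^\perp\rangle$. At each $q$, the normal part $\xi^\perp$ is independent of the standard Gaussian vector $s_\xi(q)$. Hence $Tu=\mathsf t(q)\bar u$ for a bundle map $\mathsf t$ with $|\mathsf t|+|\nabla\mathsf t|\le C$, and
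$$\|T-T_0\|\le C\varepsilon.\tag{6.1}$$

Define $T^\dagger$ by $[u,T^\dagger w]=\langle Tu,w\rangle_K$. Then $T^\dagger w=(-1)^{\hat N}\mathsf t^*Kw$, where $\mathsf t^*$ is the pointwise adjoint for the fibre metrics of §2. This form does not depend on $v$. By (2.2), $\|dT^\dagger w\|\le C(\|w\|+\|\nabla w\|)$.

Now $W$ is the Hodge Laplacian of the metric $g_K=g(K^{-1}\cdot,\cdot)$ with weight $e^{-U_K}$, where $U_K=U-\frac12\log\det K$. The curvature of $g_K$ is $O(1)$. So is the $g_K$-Hessian of $U_K$, because the two connections differ by $O(\varepsilon)$ and $dU=O(1/\varepsilon)$. The weighted Weitzenböck formula gives $\|\nabla w\|^2\le C\langle(W+1)w,w\rangle_K$.

Also, (2.3) gives $d^\dagger\pi^*w=-v_i\iota_i\pi^*w$. Therefore
$$\|dT^\dagger w\|^2\le C\langle(W+1)w,w\rangle_K,\qquad\|d^\dagger\pi^*w\|\le C\|w\|.\tag{6.2}$$

### 6.2 Almost inverse maps

For $0<\delta\le c$, put
$$S=\Pi_\delta\pi^*,\qquad\eta=(\varepsilon^{1/3}+\delta)^{1/4},\qquad\delta'=\delta^{5/2}.$$
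Thus $S$ is a chain map from forms on $Q$ to $E_\delta$. Let $F_{\delta'}$ be the spectral subspace of $W$ for $[0,\delta']$, with orthogonal projector $\Pi'$.

**Proposition 7.** *With $T$ restricted to $E_\delta$,*
$$\|T-S^*\|+\|T^*T-1\|+\|ST-1\|\le C\eta,\tag{6.3}$$
$$\|\Pi'(1-TS)\Pi'\|\le C\eta.\tag{6.4}$$
*In particular, $\|S\|,\|T\|\le1+C\eta$.*

*Proof.* For $u\in E_\delta$, (5.2) gives $\|Pu\|\le C\delta\|u\|$. Apply Proposition 6 with $z=0$ and $\sigma=\eta$, so that $\mathcal E\le C\eta\|u\|$.

By (2.6), $S^*=K^{-1}T_1$ on $E_\delta$. Together with (6.1), the first estimate in (3.3) bounds $T-S^*$, and the second bounds $T^*T-1$. These two bounds imply the one on $ST-1$.

For (6.4), take unit vectors $w,w'\in F_{\delta'}$. Since $T\pi^*=1$, we have $w-TSw=T(1-\Pi_\delta)\pi^*w$. Moreover,
$$(1-\Pi_\delta)\pi^*w=dG_\delta d^\dagger\pi^*w+d^\dagger G_\delta\pi^*dw.$$
It follows that
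$$\langle(1-TS)w,w'\rangle_K=\langle TG_\delta d^\dagger\pi^*w,\,d^*w'\rangle_K+[G_\delta\pi^*dw,\,dT^\dagger w'].$$
Both $dw$ and $d^*w'$ have norm at most $\sqrt{\delta'}$. By (6.2), the right side is $O(\sqrt{\delta'}/\delta)=O(\delta^{1/4})$. $\square$

For small $\eta$, the chain maps $ST$ on $E_\delta$ and $\Pi'TS$ on $F_{\delta'}$ are invertible. So $T$ and $S$ are both injective in cohomology. The cohomology of $E_\delta$ is $\ker P$, and that of $F_{\delta'}$ is $H^*(Q)$. This completes Theorem 1(a).

### 6.3 Eigenvalues

Let $E$ be a cochain complex with an inner product. For exact $w$, put $|w|_-=\inf\{\|u\|:du=w\}$. Set
$$\nu_{k,j}(E)=\inf_{\substack{\mathcal L\subset dE^k\\ \dim\mathcal L=j}}\ \sup_{0\ne w\in\mathcal L}\frac{\|w\|^2}{|w|_-^2},\qquad\inf\emptyset=\infty.$$
For a finite-dimensional complex, and for a weighted de Rham complex on $Q$, this is the $j$-th nonzero eigenvalue on closed $(k+1)$-forms. This is Dodziuk's formula [Do], a consequence of the Hodge decomposition.

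Suppose $\alpha:E\to F$ and $\beta:F\to E$ are chain maps with $\beta\alpha=1$. Then $\alpha$ is injective, $\|\alpha w\|\le\|\alpha\|\|w\|$, and $|w|_-\le\|\beta\|\,|\alpha w|_-$. Hence
$$\nu_{k,j}(F)\le\|\alpha\|^2\|\beta\|^2\,\nu_{k,j}(E).\tag{6.5}$$

*Proof of Theorem 1(b).* The description of the spectrum in degree $k$ is the Hodge decomposition of $E_\delta$. Write $\lambda$ and $\nu$ for $\lambda_{k,j}$ and $\nu_{k,j}$ in the present units.

If $\lambda$ exists and is small, take $\delta=\lambda$. Apply (6.5) to $\alpha=T$, from $E_\delta$ to the de Rham complex, and to $\beta=(ST)^{-1}S$. This gives
$$\nu\le\big(1+C(\varepsilon^{1/12}+\lambda^{1/4})\big)\lambda.$$

If $\nu$ is small, take $\delta'=\nu$, so that $\delta=\nu^{2/5}$. Apply (6.5) to $\alpha=S:F_{\delta'}\to E_\delta$ and to $\beta=(\Pi'TS)^{-1}\Pi'T$. Then $\lambda$ exists and
$$\lambda\le\big(1+C(\varepsilon^{1/12}+\nu^{1/10})\big)\nu.$$
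After decreasing $c$, each hypothesis in (b) implies both inequalities. $\square$

### 6.4 Heat semigroups

*Proof of Theorem 1(c).* By (5.3) we may assume $t\ge C$. Take $\delta=t^{-1/3}$, so that $\eta\le C(\varepsilon+1/t)^{1/12}$ and $\delta'=t^{-5/6}$.

Consider the self-adjoint operators $D_E=\sqrt t\,(d+d^\dagger)$ on $E_\delta$ and $D_Q=\sqrt t\,(d+d^*)$ on $Q$. Let $\operatorname{Im}\zeta=\pm1$. For $u_0\in E_\delta$ and a smooth form $w_0$, put $u=(\zeta-D_E)^{-1}u_0$ and $w=(\bar\zeta-D_Q)^{-1}w_0$. Using $Td=dT$,
$$\big\langle\big((\zeta-D_Q)^{-1}T-T(\zeta-D_E)^{-1}\big)u_0,\,w_0\big\rangle_K=\sqrt t\,\big(\langle Tu,dw\rangle_K-\langle Td^\dagger u,w\rangle_K\big).$$

The right side vanishes if $T$ is replaced by $S^*$, because $Sd=dS$. We may therefore replace $T$ there by $T-S^*$. We have $\|w\|\le\|w_0\|$ and $\sqrt t\|dw\|\le\|D_Qw\|\le(1+|\zeta|)\|w_0\|$, and likewise for $u$ and $d^\dagger u$. By (6.3), the difference of resolvents has norm at most $C\eta(1+|\zeta|)$.

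Integrating against $e^{-\zeta^2}$ over the boundary of the strip $|\operatorname{Im}\zeta|\le1$ gives
$$\|e^{-tW}T-Te^{-tP}\|\le C\eta\qquad\text{on }E_\delta.$$
Combining this with (5.3) and (6.1),
$$T_0e^{-tP}\pi^*=e^{-tW}TS+O(\eta).$$

Finally, let $R=1-S^*S$. By (6.3), $R=1-TS+O(\eta)$ and $R^2-R=S^*(SS^*-1)S=O(\eta)$. By (6.4), $\|\Pi'R\|^2=\|\Pi'R^2\Pi'\|\le C\eta$. Hence
$$\|e^{-tW}(1-TS)\|\le C\sqrt\eta+Ce^{-t\delta'}\le C(\varepsilon+1/t)^{1/24}.\qquad\square$$

## 7. Proofs of the corollaries

We return to the original units. Let $W^0$ be the operator of §1.2 with $K$ replaced by the identity, and let $\nu^0_{k,j}(V)$ be its eigenvalues. Then $hW^0$ is unitarily equivalent to the Witten Laplacian $\Delta_{V/2,h}$ of [LNV1, LNV2].

*Proof of Corollary 2.* For Morse $V$, the main theorem of [LNV2] gives
$$\lim_{h\to0}\ \max\big(0,-h\log\nu^0_{k,j}(V)\big)=\ell_{k,j}(V).\tag{7.1}$$
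Apply (6.5) to the identity map between the complexes with weights $e^{-V/h}$ and $e^{-V'/h}$. This shows that, for every $h$,
$$|h\log\nu^0_{k,j}(V)-h\log\nu^0_{k,j}(V')|\le2\|V-V'\|_\infty.$$
The stability theorem for bar codes [CEH, CSGO] gives the same bound for $|\ell_{k,j}(V)-\ell_{k,j}(V')|$. Morse functions are uniformly dense. Hence (7.1) holds for every smooth $V$, as conjectured in [LNV2].

If $\gamma\ge h^\theta$, then $\Lambda\le C_Vh^{-2\theta}$ and $\varepsilon\le h^{1/2-\theta}$. For $\theta$ small, $\Lambda^a\varepsilon^{1/12}\to0$, so Theorem 1 applies.

The fields $\gamma K$ and $(\gamma K)^{-1}$ are bounded by a power of $1/h$. By (6.5), so are the ratio $\gamma\nu_{k,j}/\nu^0_{k,j}$ and its inverse. The corollary now follows from (7.1) and Theorem 1(b). $\square$

*Proof of Corollary 3.* Consider two inner products on forms, each given by a smooth metric and a smooth density times $e^{-V/h}$. They satisfy $\langle\cdot,\cdot\rangle_2=\langle B\,\cdot,\cdot\rangle_1$ for a bundle map $B$ independent of $h$. Let $F^i$ be the spectral subspace for $[0,\sqrt h]$ of the corresponding operator $h(dd^*+d^*d)$.

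Suppose that $\|(B-1)w\|\le\eta\|w\|$ on $F^1$ and on $F^2$. The inclusion of $F^1$ in the second complex has norm at most $1+O(\eta)$. So does its left inverse, the $\langle\cdot,\cdot\rangle_1$-orthogonal projection, because the adjoint of that projection is $B^{-1}|_{F^1}$. Both are chain maps. By (6.5) and symmetry, the exponentially small eigenvalues of the two operators have ratio $1+O(\eta)$.

(ii) Given $\eta>0$, choose $m$ with $|m-1|\le\eta$ on $[0,\infty)$. Compare $K$ with the field in the statement. Then $B=1+O(\eta)$ on the critical set.

Both operators are conjugate to $h\Delta+|dV|^2/4h+O(1)$, for their respective metrics. So elements of $F^i$ satisfy $\||dV|w\|=O(\sqrt h)\|w\|$ and concentrate on the critical set. The eigenvalue ratios are thus $1+O(\eta)+o(1)$. Apply Corollary 2 and let $\eta\to0$.

(i) At each critical point $y$, take an orthonormal eigenbasis of the Hessian, and let $K_i$ be the corresponding eigenvalues of $K$. Choose a smooth metric $g'$ that is diagonal in this basis at $y$, with entries $a_i$ satisfying
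$$\prod_ia_i^{1/2}\prod_{\mu_i<0}a_i^{-1}=\prod_{\mu_i<0}K_i.\tag{7.2}$$
Compare $\langle\cdot,\cdot\rangle_K$ with the product defined by $g'$ and $e^{-V/h}d\mathrm{vol}_{g'}$. By (7.2), $B(y)$ fixes $\omega_y=\bigwedge_{\mu_i<0}dx^i$.

By the harmonic approximation [HS], each $F^i$ has an orthonormal basis indexed by the critical points. Up to $o(1)$ in norm, the element indexed by $y$ concentrates at $y$ and is a scalar function times $\omega_y$. The comparison above therefore holds with $\eta=o(1)$.

For the metric $g'$, Theorem 1.1 of [LNV1] gives the eigenvalue
$$\frac{\varkappa^2}{2\pi}\frac{\Theta'(y')}{\Theta'(y)}\,e^{-(V(y')-V(y))/h}(1+O(h)),\qquad\Theta'=\prod_i\Big|\frac{\mu_i}{a_i}\Big|^{-1/2}\prod_{\mu_i<0}\frac{|\mu_i|}{a_i}.$$
For $\mu_i<0$ we have $K_i|\mu_i|=\frac12\big(\sqrt{\gamma^2+4|\mu_i|}-\gamma\big)$. So (7.2) gives $\Theta'=\Theta_\gamma$, and Corollary 2 concludes the proof. $\square$
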